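\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,enumitem}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\nrm}[1]{\|#1\|}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\clip}{clip}
\newcommand{\lbn}{\textsc{Lazy-Ball-Newton}}
\newcommand{\trs}{\textsc{Trust-Region}}
\newcommand{\upd}{\textsc{Update}}
\newcommand{\lra}{\textsc{Low-Rank}}
\newcommand{\prox}{\textsc{Prox}}
\renewcommand{\algorithmicrequire}{\textbf{Input:}}

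\title{\textbf{A Work-Efficient Newton Algorithm for\\ Parallel Stochastic Convex Optimization}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a parallel algorithm for minimizing a Lipschitz convex function over the unit ball of $\R^d$ from stochastic subgradients. It reaches error $\eps$ in depth $\tO(\min\{\eps^{-2},d^{1/3}\eps^{-2/3}\})$ with $\tO(\eps^{-2})$ queries and $\tO(d\eps^{-2})$ total work, which is the running time of SGD up to logarithmic factors. This combination was previously known only under the conjecture that the matrix multiplication exponent is $2$. The main ingredient is a new stability property of Gaussian smoothing: the Hessians at two points nearly agree outside a subspace whose dimension is controlled by the Bregman divergence between the points, however far apart they are.
\end{abstract}

\section{Introduction}
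Stochastic gradient descent (SGD) minimizes a Lipschitz convex function on $\R^d$ to error $\eps$ with $O(\eps^{-2})$ stochastic subgradients and $O(d\eps^{-2})$ arithmetic operations. Its steps must be taken one after another. A basic question is how much shorter this chain of dependent operations, the \emph{depth}, can be made without increasing the total number of operations, the \emph{work}.

The study of this question goes back to \citet{nem94}. For $\eps\gtrsim d^{-1/4}$, parallel queries save at most logarithmic factors \citep{bubeck19}. For smaller $\eps$, randomized smoothing gives depth $\tO(d^{1/4}\eps^{-1})$ at the work of SGD \citep{duchi12}. \citet{bubeck19} reduced the number of \emph{rounds of queries} to $\tO(d^{1/3}\eps^{-2/3})$, and \citet{carmon23} did so with only $\tO(\eps^{-2})$ queries. However, the computation between rounds kept the depth of their method at $\tO(d^{1/4}\eps^{-1})$, and they left open whether this gap can be closed.

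\citet{jst24} closed it with a Newton method, at a price in work. Each iteration of their method draws about $T=d^{-1/3}\eps^{-4/3}$ samples and processes them by fast matrix multiplication. The resulting work exceeds that of SGD by a factor $T^{\omega-2}$, where $\omega$ is the matrix multiplication exponent. Thus the best depth and the best work could be had together only if $\omega=2$ (Table~\ref{tab:results}).

\begin{table}[h]
\centering
\caption{Guarantees for $d^{-1}\le\eps\le d^{-1/4}$, omitting logarithmic factors. All five methods make $\eps^{-2}$ queries.}\label{tab:results}
\def\arraystretch{1.3}
\begin{tabular}{llll}
\toprule
Algorithm & Query rounds & Depth & Work\\
\midrule
SGD \citep{ny83} & $\eps^{-2}$ & $\eps^{-2}$ & $d\eps^{-2}$\\
\citet{duchi12} & $d^{1/4}\eps^{-1}$ & $d^{1/4}\eps^{-1}$ & $d\eps^{-2}$\\
\citet{carmon23} & $d^{1/3}\eps^{-2/3}$ & $d^{1/4}\eps^{-1}$ & $d\eps^{-2}$\\
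\citet{jst24} & $d^{1/3}\eps^{-2/3}$ & $d^{1/3}\eps^{-2/3}$ & $d\eps^{-2}\cdot(d^{-1/3}\eps^{-4/3})^{\omega-2}$\\
\midrule
\textbf{Theorem~\ref{thm:main}} & $d^{1/3}\eps^{-2/3}$ & $d^{1/3}\eps^{-2/3}$ & $d\eps^{-2}$\\
\bottomrule
\end{tabular}
\end{table}

\subsubsection*{Our results}
We remove this overhead unconditionally and at every accuracy (Theorem~\ref{thm:main}). The only fact we need about matrix multiplication is $\omega<5/2$ \citep{cw82}.

Our method, \lbn{}, is presented in Section~\ref{sec:results}. It takes $K\approx d^{1/3}\eps^{-2/3}$ accelerated trust-region steps on a Gaussian smoothing of the objective, and it repairs an earlier preconditioner at each step. Three facts make this cheap.
\begin{enumerate}[itemsep=0.1em]
\item Measure Bregman divergence in units of $\eps/K$. If two points are at divergence $D$, then their regularized Hessians nearly agree outside a subspace of dimension $\tO(1+D^2)$ (Lemma~\ref{lem:drift}).
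\item A preconditioner that is wrong on $k$ dimensions can be repaired from noisy Hessian-vector products in polylogarithmic depth and $\tO(dT\sqrt{k+1})$ work (Lemma~\ref{lem:update}). The cost is therefore \emph{linear} in $D$.
\item If the iterates are averaged with earlier ones on a dyadic schedule, then the divergences we pay for sum to $\tO(K)$ (Lemma~\ref{lem:outer}).
\end{enumerate}
The total work is thus $\tO(dTK)=\tO(d\eps^{-2})$. Section~\ref{sec:compare} compares this with related methods and lower bounds.

\section{Preliminaries}\label{sec:setting}
Let $\cB$ be the Euclidean unit ball of $\R^d$. We consider the problem of computing a point whose value is close to $f^*=\min_{x\in\cB}f(x)$. We write $\nrm{\cdot}$ for the Euclidean and operator norms, $\nrm{\cdot}_F$ for the Frobenius norm, and $M_+$ for the positive part of a symmetric matrix $M$.

\begin{assumption}\label{a1}
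The function $f:\R^d\to\R$ is convex. A query at $x$ returns a fresh random vector $g(x)$ with $\E g(x)\in\partial f(x)$ and $\E\nrm{g(x)}^2\le1$.
\end{assumption}
In particular $f$ is $1$-Lipschitz. For second moment $G^2$ and radius $B$, replace $\eps$ by $\eps/(GB)$ throughout. The following condition simplifies the analysis, and we remove it in Appendix~\ref{app:main}.
\begin{assumption}\label{a2}
In addition to Assumption~\ref{a1}, $f$ has a global minimizer $x^*\in\cB$.
\end{assumption}

As in \citet{jst24}, we count operations on real numbers, and oracle calls are counted separately. Two $n\times n$ matrices can be multiplied in $O(n^{5/2})$ work and $O(\log n)$ depth, by recursing on a bilinear algorithm of \citet{cw82}. The notation $\tO$ hides factors polylogarithmic in $d/\eps$.

Next, we introduce the smoothing. For $\rho>0$ and independent standard Gaussian vectors $\xi,\xi'$, let
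\[
h(x)=\E f(x+\rho\xi'),\qquad F(x)=\E h(x+\rho\xi),\qquad H(x)=\nabla^2F(x).
\]
Both $h$ and $F$ are convex and smooth, with bounded derivatives of every positive order, and $f\le F\le f+\sqrt{2d}\,\rho$. Gaussian integration by parts gives
\begin{equation}\label{eq:stein}
\nabla F(x)=\E\, g(x+\rho\xi+\rho\xi'),\qquad H(x)=\rho^{-1}\E\big[g(x+\rho\xi+\rho\xi')\,\xi^\top\big].
\end{equation}
Likewise $\nabla^2h(x)=\rho^{-1}\E[g(x+\rho\xi')\xi'^\top]$. By Bessel's inequality,
\begin{equation}\label{eq:frob}
\nrm{\nabla^2h(x)}_F\le1/\rho,\qquad \nrm{H(x)}_F\le1/\rho .
\end{equation}
The Bregman divergence and the normalized regularized Hessian are
\[
D(a,b)=F(a)-F(b)-\inner{\nabla F(b)}{a-b},\qquad A_\mu(x)=I+H(x)/\mu .
\]

Finally, we recall the \emph{median trick} \citep{ny83}. Take $O(\ell)$ independent unbiased estimates, each with variance at most $v$, of a point in a Euclidean space. The estimate with the smallest median distance to the others has error at most $6\sqrt v$, except with probability $e^{-\ell}$.

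\section{Main results}\label{sec:results}
Algorithm~\ref{alg:main} takes a point with error at most $\Delta\le1$ and reduces the error by a constant factor. Its hyperparameters are listed in Table~\ref{tab:params}. Let $j(t)$ be the exponent of the largest power of two dividing $t$, and call $t^-=t-2^{j(t)}$ the \emph{parent} of $t$. All lemmas below are stated under Assumption~\ref{a2}.

\begin{algorithm}[H]
\caption{\lbn$(x_0,\Delta)$}\label{alg:main}
\begin{algorithmic}
\STATE $z_0=0$, and $S_0^\mu=\upd(I,I,A_\mu(x_0))$ for all $\mu\in\Lambda$
\FOR{$t=1,\dots,K$}
\STATE $y_t=(x_{t-1}+\alpha z_{t-1})/(1+\alpha)$
\STATE $(w_t,\mu_t)=\trs(y_t,x_{t-1},\{S^\mu_{t-1}\})$, and $\theta_t=\lambda/\mu_t$
\STATE $\hat g_t=$ average of $T$ fresh samples of $g(w_t+\rho\xi+\rho\xi')$
\STATE $z_t=$ projection of $z_{t-1}-(\alpha\theta_t/\Delta)\hat g_t$ onto $\cB$, and $x_t'=(1-\theta_t)x_{t-1}+\theta_tw_t$
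\STATE $x_t=\frac{1}{j(t)+1}\big(x_t'+\sum_{i=1}^{j(t)}x_{t-2^i}\big)$ \hfill $\triangleright$ Dyadic averaging
\STATE $S_t^\mu=\upd(S^\mu_{t^-},A_\mu(x_{t^-}),A_\mu(x_t))$ for all $\mu\in\Lambda$ \hfill $\triangleright$ Repair the parent's preconditioner
\ENDFOR
\STATE \textbf{Return:} $\bar w=\sum_t\theta_tw_t/\sum_t\theta_t$
\end{algorithmic}
\end{algorithm}

\begin{table}[H]
\centering
\def\arraystretch{1.2}
\begin{tabular}{ll}
\toprule
Hyperparameter setting & Description\\
\midrule
$\ell=\lceil C_0\log(2d/\Delta)\rceil$, \ $\delta=1/(100\ell^2)$ & Logarithmic factor, spectral tolerance\\
$\rho=\Delta/(1000\sqrt d)$, \ $r=\delta\rho/(60\sqrt\ell)$ & Smoothing and trust-region radii\\
$K$: least power of two with $\alpha:=1400\ell/K\le(r^2/2)^{1/3}$ & Iterations, momentum\\
$\lambda=\Delta/\alpha^2$, \ $\Lambda=\{\lambda,2\lambda,\dots,2^J\lambda\}$, \ $J\ge0$ least with $2^J\lambda\ge1/r$ & Regularization levels\\
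$\sigma^2=\Delta^2/(1400\alpha)$, \ $\eta=\sigma/(2J+2)$, \ $T=\lceil\sigma^{-2}\rceil$ & Gradient accuracies, batch size\\
\bottomrule
\end{tabular}
\caption{Hyperparameters. Here $C_0$ is a sufficiently large universal constant.}\label{tab:params}
\end{table}

These settings give
\begin{equation}\label{eq:params}
\lambda r^2\ge2\alpha\Delta,\quad \sigma\le\lambda r/50,\quad (\lambda\rho)^{-2}\le T\le K^2,\quad K=\tO(d^{1/3}\Delta^{-2/3}),\quad KT=\tO(K+\Delta^{-2}).
\end{equation}
For large $C_0$, the number $e^{\ell}$ exceeds any fixed polynomial in $d\ell/\Delta$. In particular $\ell\ge\log_2K+2$, and $\tau:=e^{-\ell/2}/\rho\le\delta\lambda$. We say that an event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $e^{-\ell}(d\ell/\Delta)^{O(1)}$.

Trust-region Newton methods rely on the Hessian being stable on small balls \citep{bach10,ksj18,carmon20}. For Gaussian smoothing, this property is due to \citet{jst24}.

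\begin{lemma}[cf.\ Corollary 1 of \citealp{jst24}]\label{lem:local}
If $\mu\ge\lambda$ and $\nrm{a-b}\le20r$, then $A_\mu(a)\preceq e^{\delta/2}A_\mu(b)$.
\end{lemma}

This lemma says nothing about successive iterates, because momentum can carry them much farther than $r$. To compare distant points, we allow a few exceptional directions.

\begin{definition}
Positive definite matrices $A,A'$ are \emph{$(\beta,k)$-close} if $e^{-\beta}v^\top Av\le v^\top A'v\le e^{\beta}v^\top Av$ for all $v$ in some subspace of codimension at most $k$. A square matrix $S$ is a \emph{$\vartheta$-preconditioner} for $A$ if the spectrum of $S^\top AS$ lies in $[e^{-\vartheta},e^{\vartheta}]$.
\end{definition}

The next lemma is our main structural result. Both lemmas are proved in Appendix~\ref{app:stability}.

\begin{lemma}\label{lem:drift}
For all $a,b\in\R^d$ and $\beta\in(0,1]$, both $\nrm{(H(a)-(1+\beta)H(b))_+}_F$ and $\nrm{(H(b)-(1+\beta)H(a))_+}_F$ are at most
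\[
\tau+\frac{5\ell}{\beta\rho^2}\Big(\ell\,D(a,b)+e^{-2\ell}\frac{\nrm{a-b}^2}{\rho}\Big).
\]
Consequently, if $\nrm{a-b}\le5K$ and $\mu\ge\lambda$, then $A_\mu(a)$ and $A_\mu(b)$ are $(\delta/2,k)$-close with
\[
\sqrt k=\tO\big(1+D(a,b)/(\mu\rho^2)\big).
\]
\end{lemma}

We must therefore bound the divergence between each iterate and its parent. The usual analysis of acceleration controls only neighboring iterates. Dyadic averaging supplies the rest, because each average lowers the potential function by a Jensen gap, and a Jensen gap is a sum of Bregman divergences. Apart from this averaging, the outer loop is the method of \citet{ms13} with the damped momentum of \citet{carmon22}. Averaging with a single snapshot is used by \citet{az17} for variance reduction. We require each trust-region step to satisfy
\begin{equation}\label{eq:step}
\nrm{w-y}\le7r,\qquad \nrm{\nabla F(w)-\mu(y-w)}\le\sigma,\qquad\text{and}\qquad \mu=\lambda\ \text{ or }\ \nrm{w-y}\ge r .
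\end{equation}

\begin{lemma}\label{lem:outer}
Let $x_0\in\cB$ and $f(x_0)-f^*\le\Delta$. Let $\mathcal E$ be the event that $(y_t,w_t,\mu_t)$ satisfies \eqref{eq:step} for every $t$. With probability at least $\Pr(\mathcal E)-1/10$, the event $\mathcal E$ holds, $f(\bar w)-f^*\le\Delta/19$, and
\[
\sum_{t=1}^K\big[D(x_{t^-},x_t)+\theta_tD(x_{t-1},w_t)\big]\le K\lambda r^2 .
\]
\end{lemma}

The proof is in Appendix~\ref{app:outer}. We now show how to achieve \eqref{eq:step}. Algorithm~\ref{alg:trs} first searches a geometric grid of regularization parameters using noisy solves, as \citet{bullins21} do for stochastic trust-region subproblems. It then makes the gradient small by recursive regularization \citep{az18}. Its subroutine $\prox(v,c,\mu)$ approximately minimizes $F+\frac\mu2\nrm{\cdot-c}^2$ by $O(\ell)$ steps
\begin{equation}\label{eq:prox}
v\leftarrow v-\tfrac1{2\mu}\,\bar S^\mu(\bar S^\mu)^\top\big(\tilde\nabla F(v)+\mu(v-c)\big).
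\end{equation}
Here $\tilde\nabla F(v)$ is computed from $\tO(T)$ fresh samples by the median trick, and has error at most $\eta/10$ w.h.p.

\begin{algorithm}[H]
\caption{\trs$(y,x,\{S^\mu\})$}\label{alg:trs}
\begin{algorithmic}
\STATE $v\leftarrow y$
\FOR{$\mu=2^J\lambda,2^{J-1}\lambda,\dots,\lambda$}
\STATE $\bar S^\mu=\upd(S^\mu,A_\mu(x),A_\mu(y))$, and $v\leftarrow\prox(v,y,\mu)$
\STATE \textbf{if} $\nrm{v-y}>2r$ or $\mu=\lambda$ \textbf{then break}
\ENDFOR
\STATE $c\leftarrow y$
\FOR{$\mu'=2\mu,4\mu,\dots,2^J\lambda$}
\STATE $c\leftarrow(c+v)/2$, and then $v\leftarrow\prox(v,c,\mu')$
\ENDFOR
\STATE \textbf{Return:} $(v,\mu)$
\end{algorithmic}
\end{algorithm}

Call a symmetric matrix \emph{thin} if it is stored as $VCV^\top$, where the number of columns of $V$, its \emph{width}, is $\tO(\min\{d,T\})$. All our preconditioners are stored as products of at most $2\ell^2$ factors $I+X$ with $X$ thin.

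\begin{lemma}\label{lem:trs}
Let $\nrm{x-y}\le4K$, and let $S^\mu$ be a $(0.4-40\ell\delta)$-preconditioner for $A_\mu(x)$ for each $\mu\in\Lambda$. Then w.h.p.\ Algorithm~\ref{alg:trs} returns a pair $(w,\mu)$ satisfying \eqref{eq:step}, and uses $\tO(1)$ depth, $\tO(T)$ queries and $\tO\big(dT(1+D(x,w)/(\mu\rho^2))\big)$ work.
\end{lemma}

The proof is in Appendix~\ref{app:trs}. It remains to repair preconditioners. The sample Hessians from \eqref{eq:stein} are not symmetric and need not be accurate in operator norm. They are accurate only on each fixed vector, which motivates the following definition.

\begin{definition}
A random matrix $\hat M$ is a \emph{$\nu$-estimator} of a symmetric matrix $M$ if $\E\hat M=M$ and $\E\nrm{(\hat M-M)v}^2\le\nu\nrm v^2$ for all $v$. We call $M$ \emph{accessible} if the following holds for every $\nu\ge\ell^{-O(1)}$. A fresh $\nu$-estimator can be drawn with $\tO(T)$ parallel queries, and it can be multiplied by any $d\times b$ matrix with $b=\tO(\min\{d,T\})$ in $\tO(1)$ depth and $\tO(dT\sqrt b)$ work.
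\end{definition}

\begin{lemma}\label{lem:lra}
There is a procedure \lra{} with the following guarantee. Let $N$ be accessible with $\nrm N\le1$, and suppose that $N$ has at most $k=\tO(\min\{d,T\})$ eigenvalues of magnitude above $\delta$. Without knowing $k$, w.h.p.\ $\lra(N)$ returns a thin $X$ with $\nrm{X-N}\le2\delta$, and uses $\tO(1)$ depth, $\tO(T)$ queries and $\tO(dT\sqrt{k+1})$ work.
\end{lemma}

Algorithm~\ref{alg:update} moves from the old matrix to the new one in steps that change it by at most a factor of two. At each step it corrects only the eigenvalues that have left the allowed range.

\begin{algorithm}[H]
\caption{\upd$(S,A,A')$}\label{alg:update}
\begin{algorithmic}
\REQUIRE A $\vartheta$-preconditioner $S$ for $A$. The bound $\vartheta$ is stored with $S$.
\FOR{$s=2^{-\ell},2^{-\ell+1},\dots,\frac14,\frac12,\frac34,\dots,1-2^{-\ell},1$}
\STATE Define implicitly $M=S^\top((1-s)A+sA')S$
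\STATE Let $\psi(u)=\sqrt{\bar u/u}-1$, where $\bar u$ is the point of $[e^{-\vartheta-\delta},e^{\vartheta+\delta}]$ nearest to $u$
\STATE Let $p$ be a polynomial within $\delta$ of $\psi$ on $[\frac13,3]$ \hfill $\triangleright$ See Lemma~\ref{lem:poly}
\STATE $S\leftarrow S\,(I+\lra(p(M)))$, and $\vartheta\leftarrow\vartheta+20\delta$
\ENDFOR
\STATE \textbf{Return:} $S$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:update}
Let $\mu\in\Lambda$, and let each of $A,A'$ be either $I$ or $A_\mu(x)$ for some point $x$. Let $k$ be the least integer for which they are $(\delta,k)$-close. Then $k=\tO(\min\{d,T\})$. If $S$ is a $\vartheta$-preconditioner for $A$ and $\vartheta+40\ell\delta\le0.4$, then w.h.p.\ Algorithm~\ref{alg:update} returns a $(\vartheta+40\ell\delta)$-preconditioner for $A'$, and uses $\tO(1)$ depth, $\tO(T)$ queries and $\tO(dT\sqrt{k+1})$ work.
\end{lemma}

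Lemmas~\ref{lem:lra} and~\ref{lem:update} are proved in Appendix~\ref{app:update}. Combining the pieces gives our main result, which is proved in Appendix~\ref{app:main}.

\begin{theorem}\label{thm:main}
Let $f$ satisfy Assumption~\ref{a1} and let $\eps\in(0,1)$. There is a randomized algorithm that returns $\hat x\in\cB$ with $\E f(\hat x)-f^*\le\eps$ and always uses
\[
\tO\big(\min\{\eps^{-2},\,d^{1/3}\eps^{-2/3}\}\big)\text{ depth and rounds of queries},\qquad \tO(\eps^{-2})\text{ queries},\qquad \tO(d\eps^{-2})\text{ work}.
\]
\end{theorem}

\section{Comparison with related methods and lower bounds}\label{sec:compare}
We ignore logarithmic factors in this section.

\subsubsection*{Comparison with parallel methods}
For $\eps\le d^{-1/4}$, Theorem 1 of \citet{jst24} gives our depth with work $d^{(5-\omega)/3}\eps^{-(4\omega-2)/3}$. They also give intermediate trade-offs between work and depth. At $\eps=d^{-1/2}$ and $\eps=d^{-1}$, their work is $d^{2+(\omega-2)/3}$ and $d^{\omega+1}$, whereas ours is $d^2$ and $d^3$. The recently announced bound $\omega\le9/4$ \citep{openai26} would shrink this gap but not close it, and we do not use it. Among methods with the work of SGD, the best previous depth was $d^{1/4}\eps^{-1}$, which we improve by the factor $(d^{-1/4}/\eps)^{1/3}$.

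More recently, \citet{nie26} extended parallel ball acceleration to $\ell_p$ geometries, with Euclidean depth $d^{1/4}\eps^{-1}$ in this regime. \citet{kos26} study binary classification with an explicit data matrix, where their lower-depth algorithm also has an $\omega$-dependent work term.

\subsubsection*{Comparison with inverse maintenance}
Lazy low-rank updates are standard in interior-point methods \citep{ls15,cls19}, and \citet{ajk24} combine them with acceleration for $\ell_\infty$ regression. In those settings the Hessian is $A^\top WA$ for a known matrix $A$, and one tracks the diagonal weights $W$. Our Hessian has no such representation and is seen only through noise. Lemma~\ref{lem:drift} takes the place of the stability of the weights.

The exponent $5/2$ enters as follows. A repair at divergence $D$ has rank $D^2$ and costs $dT(D^2)^{\omega-2}$, which is at most linear in $D$ exactly when $\omega\le5/2$. With a slower exponent $\omega\in(5/2,3]$, the same proof gives an overhead of $T^{\omega-5/2}$ in place of $T^{\omega-2}$.

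\subsubsection*{Comparison with lower bounds}
Under Assumption~\ref{a1}, $\eps^{-2}$ queries are necessary in every dimension \citep{ny83}. Our query count is therefore optimal, and our work is the cost of reading that many vectors in $\R^d$. We do not claim that the depth is optimal. The lower bound of \citet{bubeck19} is $\min\{\eps^{-2},\sqrt d\}$, and for $\eps<1/d$ cutting-plane methods have smaller depth but make more queries \citep[Remark 1]{jst24}.

\section{Conclusion}
The depth $\tO(d^{1/3}\eps^{-2/3})$ can be attained at the total cost of SGD, because the Hessian of a Gaussian smoothing changes in few directions along a suitably averaged accelerated trajectory. Our logarithmic factors are large, and we have not analyzed finite-precision arithmetic. It remains open whether the same bounds are possible with schoolbook matrix multiplication.

\appendix

\section{Proofs of Lemmas~\ref{lem:local} and~\ref{lem:drift}}\label{app:stability}
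Write $G=\nabla^2h(x+\rho\xi)$. Then $G\succeq0$, $\nrm G_F\le1/\rho$ and $\E G=H(x)$. We use the following truncation bound. Suppose that $0\le Z\le1/\rho$, $\E Y^2\le2$, and $\Pr(Y>t)\le e^{-\ell}$ for some $t\ge0$. Splitting on the event $\{Y>t\}$ and applying Cauchy--Schwarz gives
\begin{equation}\label{eq:trunc}
\E[ZY]\le t\,\E Z+\sqrt2\,\tau .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
For unit vectors $u,v$, integration by parts gives $\partial_u(v^\top Hv)=\rho^{-1}\E[(v^\top Gv)\inner\xi u]$. Apply \eqref{eq:trunc} with $Y=\pm\inner\xi u$ and $t=\sqrt{2\ell}$. Since $\tau\le\mu$, we get $|\partial_u\log(v^\top Hv+\mu)|\le\sqrt{2\ell}/\rho$. Finally, $20r\sqrt{2\ell}/\rho\le\delta/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
Fix $W\succeq0$ with $\nrm W_F\le1$, and let $\varphi(x)=\inner W{H(x)}$. We first bound the derivative of $\varphi$ in a direction $u$ in terms of the curvature along $u$.

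We have $\partial_u\varphi=\sum_{i,j,k}W_{ij}u_k\,\E\,\partial_{ijk}h(x+\rho\xi)$. Integrate by parts in the index $j$, and then apply Cauchy--Schwarz to the form defined by $G$:
\begin{equation}\label{eq:cs}
|\partial_u\varphi|=\rho^{-1}\big|\E[u^\top GW\xi]\big|\le\rho^{-1}\sqrt{u^\top Hu}\,\sqrt{\E[\xi^\top WGW\xi]} .
\end{equation}
Integrating by parts twice gives $\E[G_{ik}(\xi_j\xi_l-\mathbf 1_{j=l})]=\rho^2\partial_{ijkl}F(x)$, which is symmetric in all four indices. We may therefore exchange the indices $j$ and $k$ in this expression. Multiplying by $W_{ij}W_{kl}$ and summing yields
\[
\E[\xi^\top WGW\xi]-\inner{W^2}{H}=\E\big[\inner WG\,Y\big],\qquad Y=\xi^\top W\xi-\tr W .
\]
Now $W^2\preceq W$, $0\le\inner WG\le1/\rho$ and $\E Y^2\le2$. Lemma 1 of \citet{lm00} states that $\Pr(Y\ge2\nrm W_F\sqrt\ell+2\nrm W\ell)\le e^{-\ell}$ for $W\neq0$, so $\Pr(Y>4\ell)\le e^{-\ell}$. By \eqref{eq:trunc},
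\[
\E[\xi^\top WGW\xi]\le(1+4\ell)\varphi+\sqrt2\tau\le5\ell(\varphi+\tau).
\]
Substituting into \eqref{eq:cs} gives
\begin{equation}\label{eq:sqrtlip}
\big|\partial_u\sqrt{\varphi+\tau}\big|\le\frac{\sqrt{5\ell}}{2\rho}\sqrt{u^\top Hu}.
\end{equation}

Next we integrate along the segment from $a$ to $b$. Let $c(s)=(b-a)^\top H(a+s(b-a))(b-a)$. Then $c(s)\le\nrm{a-b}^2/\rho$ and $D(a,b)=\int_0^1s\,c(s)\,ds$. Splitting the integral at $s=e^{-\ell}$ and using Cauchy--Schwarz on the second part,
\[
\int_0^1\sqrt{c(s)}\,ds\le e^{-\ell}\frac{\nrm{a-b}}{\sqrt\rho}+\Big(D(a,b)\int_{e^{-\ell}}^1\frac{ds}s\Big)^{1/2}.
\]
Together with \eqref{eq:sqrtlip}, this shows that
\[
\big(\sqrt{\varphi(a)+\tau}-\sqrt{\varphi(b)+\tau}\big)^2\le Q:=\frac{5\ell}{2\rho^2}\Big(\ell D(a,b)+e^{-2\ell}\frac{\nrm{a-b}^2}\rho\Big).
\]
Hence $\varphi(a)+\tau\le(1+\beta)(\varphi(b)+\tau)+(1+1/\beta)Q$, and so $\varphi(a)-(1+\beta)\varphi(b)\le\tau+2Q/\beta$. The same holds with $\varphi(a)$ and $\varphi(b)$ exchanged. The first claim follows because $\nrm{M_+}_F=\max\{\inner WM:W\succeq0,\ \nrm W_F\le1\}$.

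For the second claim, take $\beta=\delta/2$. The matrix $H(a)-(1+\beta)H(b)$ has at most $(\tau+2Q/\beta)^2/(\beta\mu)^2$ eigenvalues above $\beta\mu$. On the orthogonal complement of their eigenvectors, $v^\top A_\mu(a)v\le(1+\beta)v^\top A_\mu(b)v$. Intersect this subspace with the one for the reverse inequality. Finally, $\tau\le\mu$ and $e^{-2\ell}(5K)^2/\rho\le\mu\rho^2$, which gives the stated bound on $k$.
\end{proof}

\section{Analysis of Algorithm~\ref{alg:main}}\label{app:outer}
\begin{proof}[Proof of Lemma~\ref{lem:outer}]
We use a potential with one term for each time scale:
\[
\Psi_t=\sum_{i=0}^{\log_2K}\Big(F\big(x_{2^i\lfloor t/2^i\rfloor}\big)-f^*\Big)+\frac\Delta2\nrm{z_t-x^*}^2 .
\]
Since $f\le F\le f+\Delta/700$, we have $\Psi_t\ge0$ and $\Psi_0\le2\ell\Delta=\alpha K\Delta/700$.

Fix $t$ and write $x=x_{t-1}$, $z=z_{t-1}$, $j=j(t)$, dropping the index $t$ from $y,w,\theta,x'$. In step $t$, the point in term $i$ changes from $x_{t-2^i}$ to $x_t$ for each $i\le j$, and the other terms do not change. The sum in $\Psi$ therefore decreases by exactly $\theta(F(x)-F(w))+U_t+V_t$, where
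\begin{align*}
U_t&=(1-\theta)F(x)+\theta F(w)-F(x')=(1-\theta)D(x,x')+\theta D(w,x'),\\
V_t&=F(x')+\sum_{i=1}^jF(x_{t-2^i})-(j+1)F(x_t)=D(x',x_t)+\sum_{i=1}^jD(x_{t-2^i},x_t).
\end{align*}
Let $\Gamma_t=U_t+V_t+\theta D(x,w)$. We claim that
\begin{equation}\label{eq:parent}
D(x_{t^-},x_t)\le2\Gamma_t .
\end{equation}
If $j\ge1$, the left side is a term of $V_t$. If $j=0$, it equals $D(x,x')$. This is $\theta D(x,w)$ when $\theta=1$, and otherwise $\theta\le1/2$ and it is at most $2U_t$.

Suppose now that step $t$ satisfies \eqref{eq:step}. Put $\gamma=\theta\nabla F(w)$ and $s=y-w$, so that $\nrm{\gamma-\lambda s}\le\sigma$. We have $x-w+\alpha(z-w)=(1+\alpha)s$. By the definition of $D(x,w)$ and convexity,
\[
\theta(F(x)-F(w))+\alpha\theta(F(x^*)-F(w))\ge\theta D(x,w)+(1+\alpha)\inner\gamma s-\alpha\inner\gamma{z-x^*}.
\]
Let $\E_t$ denote expectation over $\hat g_t$ alone, which has mean $\nabla F(w)$ and variance at most $\sigma^2$. Since $x^*\in\cB$ and $\lambda=\Delta/\alpha^2$,
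\[
\frac\Delta2\nrm{z-x^*}^2-\frac\Delta2\E_t\nrm{z_t-x^*}^2\ge\alpha\inner\gamma{z-x^*}-\frac{\nrm\gamma^2+\sigma^2}{2\lambda}.
\]
Moreover,
\[
\inner\gamma s-\frac{\nrm\gamma^2}{2\lambda}=\frac\lambda2\nrm s^2-\frac{\nrm{\gamma-\lambda s}^2}{2\lambda},\qquad \inner\gamma s\ge\lambda\nrm s^2-\sigma\nrm s\ge-\frac{\sigma^2}{4\lambda}.
\]
Combine these with $F(w)-F(x^*)\ge f(w)-f^*-\Delta/700$ and $2\sigma^2/\lambda=\alpha\Delta/700$ to obtain
\begin{equation}\label{eq:descent}
\Psi_{t-1}-\E_t\Psi_t\ge\Xi_t-\frac{2\alpha\Delta}{700},\qquad \Xi_t:=\Gamma_t+\alpha\theta_t(f(w_t)-f^*)+\frac\lambda2\nrm{y_t-w_t}^2 .
\end{equation}

Let $\mathcal E_t$ be the event that \eqref{eq:step} holds in steps $1,\dots,t$. These events are decreasing, and $\mathcal E_t$ is determined before $\hat g_t$ is drawn. Multiply \eqref{eq:descent} by $\mathbf 1_{\mathcal E_t}$, sum over $t$, and use $\Psi\ge0$. This gives $\E\sum_t\mathbf 1_{\mathcal E_t}\Xi_t\le3\alpha K\Delta/700\le\alpha K\Delta/200$. All three parts of $\Xi_t$ are nonnegative. By Markov's inequality, with probability at least $\Pr(\mathcal E)-1/10$, the event $\mathcal E$ holds and $\sum_t\Xi_t\le\alpha K\Delta/20$.

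On this event, every step with $\theta_t<1$ has $\Xi_t\ge\lambda r^2/2\ge\alpha\Delta$. There are at most $K/20$ such steps, so $\sum_t\theta_t\ge19K/20$. Also $\sum_t\theta_t(f(w_t)-f^*)\le K\Delta/20$, and convexity gives $f(\bar w)-f^*\le\Delta/19$. Finally, by \eqref{eq:parent}, the sum of divergences in the lemma is at most $3\sum_t\Gamma_t\le K\lambda r^2$.
\end{proof}

\section{Proof of Lemma~\ref{lem:trs}}\label{app:trs}
We condition on the success of all gradient estimates and all calls to \upd{}. By Lemma~\ref{lem:update}, each $\bar S^\mu$ is a $0.4$-preconditioner for $A_\mu(y)$. Note that $\eta/\lambda\le r/100$.

\begin{lemma}\label{lem:prox}
Let $\phi=F+\frac\mu2\nrm{\cdot-c}^2$ have minimizer $v^*$. Suppose that $\nrm{v^*-y}\le7r$ and $\phi(v)-\phi(v^*)\le20\mu r^2$. Then $v'=\prox(v,c,\mu)$ satisfies $\phi(v')-\phi(v^*)\le\eta^2/(2\mu)$, and hence $\nrm{v'-v^*}\le\eta/\mu$.
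\end{lemma}
\begin{proof}
Write $S=\bar S^\mu$ and $e=S^{-1}(v-v^*)$. Since $A_\mu(y)\succeq I$, we have $\nrm S\le e^{0.2}\le5/4$. By Lemma~\ref{lem:local}, $S^\top A_\mu(\cdot)S$ has spectrum in $[1/2,2]$ on the ball of radius $20r$ around $y$. While $v$ is in this ball,
\[
\tfrac\mu4\nrm e^2\le\phi(v)-\phi(v^*)\le\mu\nrm e^2,
\]
and a step of \eqref{eq:prox} replaces $e$ by a vector of norm at most $\frac34\nrm e+\eta/(16\mu)$.

Initially $\nrm{v-v^*}\le\sqrt{40}\,r$ by strong convexity, so $v$ is in the ball and $\nrm e\le9r$. The bound $\nrm e\le9r$ is preserved by each step, and it implies $\nrm{v-y}\le\frac54\cdot9r+7r\le20r$. After $O(\ell)$ steps, $\nrm e\le\eta/(2\mu)$.
\end{proof}

\paragraph{The first loop.} Let $\phi_\mu=F+\frac\mu2\nrm{\cdot-y}^2$, with minimizer $w(\mu)$. We show that each call satisfies the hypotheses of Lemma~\ref{lem:prox}, with $\nrm{w(\mu)-y}\le6r$. At the top level, $\nrm{w(\mu)-y}\le1/\mu\le r$ and $\phi_\mu(y)-\min\phi_\mu\le1/(2\mu)\le\mu r^2/2$, because $F$ is $1$-Lipschitz.

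Suppose that the loop continues past level $\mu$. Then $\nrm{w(\mu)-y}\le2r+\eta/\mu\le3r$. Since $\nabla\phi_{\mu/2}(w(\mu))=\frac\mu2(y-w(\mu))$, strong convexity gives $\nrm{w(\mu/2)-w(\mu)}\le3r$. Thus $\nrm{w(\mu/2)-y}\le6r$, and
\[
\phi_{\mu/2}(v)\le\phi_\mu(v)\le\phi_\mu(w(\mu/2))+\frac{\eta^2}{2\mu}\le\min\phi_{\mu/2}+9\mu r^2+\frac{\eta^2}{2\mu}\le\min\phi_{\mu/2}+20\cdot\frac\mu2r^2 .
\]

\paragraph{The second loop.} Let $\mu$ be the level at which the first loop stops, and let $\mu_i=2^i\mu$ for $0\le i\le n$, where $\mu_n=2^J\lambda$. Let $c_i$ and $v_i$ be the center and output at level $\mu_i$, so that $c_0=y$ and $v_n=w$. Let $v_i^*$ minimize $\phi^i=F+\frac{\mu_i}2\nrm{\cdot-c_i}^2$.

Up to an additive constant, $\phi^{i+1}=\phi^i+\frac{\mu_i}2\nrm{\cdot-v_i}^2$. Hence $v_i$ is no more suboptimal for $\phi^{i+1}$ than for $\phi^i$. Also $\nabla\phi^{i+1}(v_i^*)=\mu_i(v_i^*-v_i)$, so $\nrm{v^*_{i+1}-v_i^*}\le\eta/\mu_{i+1}$. By induction, every $v_i^*$ lies within $7r$ of $y$ and Lemma~\ref{lem:prox} applies at every level. Summing the increments gives $\nrm{w-v_0^*}\le\eta/\mu$, and so $\nrm{w-y}\le7r$. If $\mu>\lambda$, then $\nrm{w-y}\ge\nrm{v_0-y}-2\eta/\mu\ge r$.

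Since $\nabla F(v_i^*)=\mu_i(c_i-v_i^*)$,
\[
\nabla F(v^*_{i+1})-\nabla F(v_i^*)=\mu_i(v_i-v_i^*)-\mu_{i+1}(v^*_{i+1}-v_i^*),
\]
which has norm at most $2\eta$. Moreover $\nrm{\nabla F(w)-\nabla F(v_n^*)}\le\eta/(\rho\mu_n)\le\eta$, and $\nabla F(v_0^*)=\mu(y-v_0^*)$. Therefore $\nrm{\nabla F(w)-\mu(y-w)}\le(2n+2)\eta\le\sigma$. This proves \eqref{eq:step}.

\paragraph{Cost.} The calls to \prox{} use $\tO(T)$ queries, $\tO(dT)$ work and $\tO(1)$ depth in total. \upd{} is called only at levels $\mu'\ge\mu$. Apply Lemma~\ref{lem:drift} to the pair $(x,w)$ and Lemma~\ref{lem:local} to the pair $(w,y)$. They show that $A_{\mu'}(x)$ and $A_{\mu'}(y)$ are $(\delta,k)$-close with $\sqrt k=\tO(1+D(x,w)/(\mu\rho^2))$. Lemma~\ref{lem:update} completes the proof.\qed

\section{Proofs of Lemmas~\ref{lem:lra} and~\ref{lem:update}}\label{app:update}
Let $m=\tO(T)$ and $b=\tO(\min\{d,T\})$. Splitting into $b\times b$ blocks shows that a $d\times m$ or $m\times d$ matrix can be multiplied by a matrix with $b$ columns in $\tO(dT\sqrt b)$ work and $\tO(1)$ depth. The same bound holds for applying a thin matrix or a preconditioner to $b$ columns.

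Each $A_\mu(x)$ with $\mu\ge\lambda$ is accessible. Indeed, by \eqref{eq:stein} and \eqref{eq:params},
\[
I+\frac1{m\mu\rho}\sum_{i=1}^mg(x+\rho\xi_i+\rho\xi_i')\,\xi_i^\top
\]
is a $\nu$-estimator with $\nu=1/(m\mu^2\rho^2)\le T/m$. Accessibility is preserved by convex combinations, by subtracting a thin matrix, and by passing to $S^\top MS$ for a stored preconditioner with $\nrm S\le5/4$. It is also preserved by polynomials of polylogarithmic degree, as the next lemma shows. We nest this construction only twice, so all overheads remain polylogarithmic.

\begin{lemma}\label{lem:poly}
Let $\psi:[-4,4]\to[-1,1]$ be $L$-Lipschitz and let $\zeta,\nu\in(0,1)$. There is a polynomial $p$ of degree $n=O(1+L/\zeta)$ with $|p|\le1$ and $|p-\psi|\le\zeta$ on $[-4,4]$. If $\nrm M\le4$, then $n$ independent $\nu/(32n^5)$-estimators of $M$ yield a $\nu$-estimator of $p(M)$, which can be applied by using each of them once.
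\end{lemma}
\begin{proof}
The polynomial exists by Jackson's theorem, after a slight rescaling. Replace $M$ by $M/4$, and expand $p=\sum_{j\le n}a_j\mathsf T_j$ in Chebyshev polynomials, so that $|a_j|\le2$. Let $\hat M_i=M+Z_i$ be $\nu'$-estimators with $\nu'=\nu/(32n^5)$. Set $\hat{\mathsf T}_0=I$, $\hat{\mathsf T}_1=\hat M_0$ and $\hat{\mathsf T}_{j+1}=2\hat M_j\hat{\mathsf T}_j-\hat{\mathsf T}_{j-1}$. Solving the recurrence gives, for a unit vector $v$,
\[
e_j:=(\hat{\mathsf T}_j-\mathsf T_j(M))v=\sum_{i<j}c_i\,\mathsf U_{j-1-i}(M)\,Z_i\hat{\mathsf T}_iv ,
\]
where $c_i\in\{1,2\}$ and the Chebyshev polynomials of the second kind satisfy $\nrm{\mathsf U_{j-1-i}(M)}\le n$. The summands are martingale differences, so $\E\nrm{e_j}^2\le4n^3\nu'\max_{i<j}(1+\E\nrm{e_i}^2)$. By induction, $\E\nrm{e_j}^2\le8n^3\nu'$. Hence $\sum_ja_j\hat{\mathsf T}_j$ is unbiased, with variance parameter at most $(2n)^2\cdot8n^3\nu'=\nu$.
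\end{proof}
The coefficients of our polynomials are polylogarithmically many numbers that depend only on the hyperparameters, and we regard them as precomputed.

The next lemma finds the outlying eigenspace of an accessible matrix. It combines a noisy power iteration \citep[cf.][]{hp14} with the adaptive range finder of \citet{hmt11}. The key observation is that a long product of noisy copies of a nearly low-rank matrix is itself nearly low-rank. Let $\delta_0=\delta/(4\ell)$.

\begin{lemma}\label{lem:range}
Let $E$ be accessible with $\nrm E\le4$, and let $\chi\in(0,1)$. Suppose that $E$ has $k=\tO(\min\{d,T\})$ eigenvalues of magnitude above $\chi$. Let $\Pi$ be the projector onto the eigenvectors with eigenvalues of magnitude at least $\chi+\delta_0$. Without knowing $k$, w.h.p.\ we can compute a thin $P$ of width $O(\ell^2(k+1))$ such that
\[
0\preceq P\preceq I,\qquad \nrm{(I-P)\Pi}_F\le0.03\,\delta_0\sqrt k ,
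\]
using $\tO(1)$ depth, $\tO(T)$ queries and $\tO(dT\sqrt{k+1})$ work.
\end{lemma}
\begin{proof}
Let $q=12\ell$. Let $\psi(u)$ be $0$ for $|u|\le\chi$, be $1$ for $|u|\ge\chi+\delta_0$, and be linear in between. Apply Lemma~\ref{lem:poly} with $\zeta=\delta_0/(100q)$ and $\nu=\delta_0^2/(10^5q)$. This gives independent $\nu$-estimators $\hat Q_1,\dots,\hat Q_q$ of $Q=p(E)$. Put $\hat R=\hat Q_q\cdots\hat Q_1$, and let $R=[\hat R^{(1)},\dots,\hat R^{(\ell)}]$ consist of $\ell$ independent copies of $\hat R$ placed side by side. We only ever apply $R$ to blocks of vectors.

\emph{The range of $R$ nearly contains that of $\Pi$.} Since $\nrm Q\le1$, induction on $q$ gives $\E\nrm{(\hat R-Q^q)v}^2\le((1+\nu)^q-1)\nrm v^2\le2q\nu\nrm v^2$. Also $\nrm{Q^q\Pi-\Pi}\le q\zeta$. By Markov's inequality, a copy satisfies
\begin{equation}\label{eq:capture}
\nrm{\hat R\Pi-\Pi}_F\le0.02\,\delta_0\sqrt k
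\end{equation}
with probability at least $3/4$. Thus w.h.p.\ some copy does.

\emph{The matrix $R$ is nearly low-rank.} Write $Q=Q_{\rm out}+Q_{\rm in}$, where $Q_{\rm out}$ has rank at most $k$ and $\nrm{Q_{\rm in}}\le1/4$. The matrices $\tilde Q_i=\hat Q_i-Q_{\rm out}$ are independent and satisfy $\E\nrm{\tilde Q_iv}^2\le\nrm v^2/8$. Hence $\E\nrm{\tilde Q_q\cdots\tilde Q_1}_F^2\le d\,8^{-q}$. By telescoping, $\hat R-\tilde Q_q\cdots\tilde Q_1$ has rank at most $qk$. Therefore $R=R_0+R_1$, where $R_0$ has rank $k'\le\ell qk$ and w.h.p.\ $\nrm{R_1}\le e^{-10\ell}$.

\emph{Finding the range.} For $b=1,2,4,\dots$, draw a standard Gaussian matrix $\Omega$ with $b$ columns and a standard Gaussian vector $\gamma$. Set
\[
Y=R\Omega,\qquad P=I-\big(I-YY^\top/\nrm Y_F^2\big)^{2^{30\ell}},
\]
with $P=0$ if $Y=0$. Stop as soon as $\nrm{(I-P)R\gamma}\le e^{-2\ell}$. Clearly $0\preceq P\preceq I$. We have $P=YCY^\top$, where $C$ is obtained from $I/\nrm Y_F^2$ by $30\ell$ steps $C\leftarrow2C-CY^\top YC$. Each trial thus takes $\tO(dT\sqrt b)$ work and $\tO(1)$ depth.

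If $\nrm{(I-P)R}>e^{-\ell}$, then the test passes with probability at most $e^{-\ell}$. So w.h.p.\ the accepted $P$ has $\nrm{(I-P)R}\le e^{-\ell}$. Together with \eqref{eq:capture}, this gives $\nrm{(I-P)\Pi}_F\le(e^{-\ell}+0.02\delta_0)\sqrt k\le0.03\delta_0\sqrt k$.

It remains to show that w.h.p.\ the test passes once $b\ge\ell qk+2$. Let the columns of $V$ be an orthonormal basis of the row space of $R_0$, and set $\Gamma=(V^\top\Omega)^\dagger V^\top$. Then $R_0\Omega\Gamma=R_0$, so
\[
R=Y\Gamma+R_1(I-\Omega\Gamma).
\]
The formula for the mean of an inverse Wishart matrix gives $\E\nrm\Gamma_F^2=k'/(b-k'-1)\le k'$. Also $\E\nrm R_F^2\le2d\ell$. Hence w.h.p.\ each of $\nrm\Gamma,\nrm\Omega,\nrm\gamma,\nrm R_F$ is at most $e^\ell$. Since $u(1-u)^{2n}\le1/n$ on $[0,1]$, we have $\nrm{(I-P)Y}\le2^{-15\ell}\nrm Y_F\le e^{-8\ell}$. Consequently,
\[
\nrm{(I-P)R\gamma}\le\big(e^{-7\ell}+2e^{-8\ell}\big)e^\ell\le e^{-2\ell}.\qedhere
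\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lra}]
Start with $X=0$ and $\chi=\delta$, and make $\ell$ passes. Throughout we maintain $\nrm X\le3$ and $\chi\le2\delta$. In a given pass let $E=N-X$, and let $\kappa$ be the number of eigenvalues of $E$ of magnitude above $\chi$. Initially $\kappa\le k$. A pass consists of three steps.
\begin{enumerate}[itemsep=0.1em]
\item Compute $P=YCY^\top$ by Lemma~\ref{lem:range}.
\item Compute $B=\hat EP$ with $\nrm{B-EP}_F\le0.1\,\delta_0\sqrt{\kappa+1}$ w.h.p., and set $X'=X+B+B^\top-\frac12(PB+B^\top P)$.
\item Replace $X$ by a thin matrix within $\delta_0$ of $\clip(X')$ in operator norm, where $\clip$ truncates the eigenvalues to $[-2,2]$. Increase $\chi$ by $3\delta_0$.
\end{enumerate}
For step 2, a fresh $\nu$-estimator has $\E\nrm{(\hat E-E)P}_F^2\le\nu\nrm P_F^2=O(\nu\ell^2(\kappa+1))$. It therefore suffices to take $\nu$ to be a small multiple of $\delta_0^2/\ell^2$ and to apply the median trick in the Frobenius norm. Each candidate is stored as $(\hat EY)CY^\top$, so the distances between candidates can be computed from Gram matrices of the same width.

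We now show that a pass halves $\kappa$. If $B$ were exactly $EP$, we would have $N-X'=(I-P)E(I-P)$. Hence $N-X'=E_1+E_2$, where $E_1=(I-P)E(I-\Pi)(I-P)$ has norm at most $\chi+\delta_0$, and
\[
\nrm{E_2}_F\le4\nrm{(I-P)\Pi}_F+3\nrm{B-EP}_F\le\tfrac12\delta_0\sqrt{\kappa+1}.
\]
The map $\clip$ is the Frobenius projection onto the symmetric matrices of operator norm at most $2$. This convex set contains $N-E_1$, so
\[
\nrm{\clip(X')-(N-E_1)}_F\le\nrm{X'-(N-E_1)}_F=\nrm{E_2}_F .
\]
The new residual is thus the sum of a matrix of operator norm at most $\chi+2\delta_0$ and a matrix of Frobenius norm at most $\frac12\delta_0\sqrt{\kappa+1}$. By Weyl's inequality, it has at most $\lfloor(\kappa+1)/4\rfloor\le\kappa/2$ eigenvalues of magnitude above $\chi+3\delta_0$. After $\ell>\log_2d$ passes there are none, and so $\nrm{N-X}\le\delta+3\ell\delta_0\le2\delta$.

To implement step 3, note that $\nrm{X'}\le2+\nrm{E_2}_F\le d+6$. Let $s(\cdot)$ be the $O(\ell)$-fold iterate of $u\mapsto(3u-u^3)/2$. The even polynomial $a(u)=u\,s(u/(d+8))$ is within $\delta_0$ of $|u|$ for $|u|\le d+8$. Hence $\frac12(a(u+2)-a(u-2))$ is within $\delta_0$ of $\clip(u)$ on the spectrum of $X'$, and it vanishes at $0$. If $X'=VC'V^\top$, then this polynomial of $X'$ has the form $VC''V^\top$. Given $V^\top V$, we obtain $C''$ with $O(\ell)$ products of matrices of the size of $C'$.

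Each pass adds only the columns of $Y$ and $\hat EY$ to $V$. The width therefore stays $\tO(k+1)$, and the stated costs follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:update}]
By \eqref{eq:frob} and \eqref{eq:params}, $H(x)/\mu$ has at most $T/\delta^2$ eigenvalues above $\delta$. This gives $k\le\min\{d,2T/\delta^2\}$.

Let $A(s)=(1-s)A+sA'$. Both $A$ and $A'$ lie between $I$ and $(1+1/(\rho\mu))I\preceq2^\ell I$. Consecutive matrices $A(s)$ in the loop, starting from $A(0)=A$, are therefore within a factor of two of each other. They are also $(\delta,k)$-close, on the same subspace as $A$ and $A'$. The loop has $2\ell$ steps, so it suffices to show that each step increases $\vartheta$ by at most $20\delta$.

Suppose that $S$ is a $\vartheta$-preconditioner for the previous matrix, with $\vartheta\le0.4$. Then $\nrm S\le5/4$, and $M=S^\top A(s)S$ is accessible with spectrum in $[1/3,3]$. By the Courant--Fischer theorem, $M$ has at most $2k$ eigenvalues outside $[e^{-\vartheta-\delta},e^{\vartheta+\delta}]$. Thus $\psi(M)$ has rank at most $2k$. Extend $\psi$ by constants outside $[1/3,3]$, so that it is $O(1)$-Lipschitz and bounded by $1$. By Lemma~\ref{lem:poly}, $N=p(M)$ is accessible, $\nrm N\le1$ and $\nrm{N-\psi(M)}\le\delta$. In particular, $N$ has at most $2k$ eigenvalues of magnitude above $\delta$. Lemma~\ref{lem:lra} returns $X$ with $\nrm{X-\psi(M)}\le3\delta$ at the stated cost.

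The singular values of $M^{1/2}(I+\psi(M))$ lie in $[e^{-(\vartheta+\delta)/2},e^{(\vartheta+\delta)/2}]$. Those of $M^{1/2}(I+X)$ differ from them by at most $6\delta$, and hence by a factor of at most $e^{8\delta}$. Therefore $S(I+X)$ is a $(\vartheta+20\delta)$-preconditioner for $A(s)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}
If $\eps>d^{-1/4}$, projected SGD gives the result. Suppose then that $\eps\le d^{-1/4}$, so that $d^{1/3}\eps^{-2/3}\le\eps^{-2}$.

\paragraph{Reduction to Assumption~\ref{a2}.} Replace $f$ by $\frac12(f+\operatorname{dist}(\cdot,\cB))$, and modify the oracle accordingly. The new function satisfies Assumption~\ref{a1} and equals $f/2$ on $\cB$. Since $f$ is $1$-Lipschitz, projecting onto $\cB$ does not increase the new function, so it has a global minimizer in $\cB$. Errors with respect to the original function are at most $2$ on $\cB$. It therefore suffices to find a point of $\cB$ with error at most $\eps/4$ for the new function, with probability at least $1-\eps/4$. From now on $f$ denotes the new function.

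\paragraph{One run of Algorithm~\ref{alg:main}.} Let $x_0\in\cB$ have error at most $\Delta$. Passing from $t$ to $t^-$ removes a one from the binary expansion of $t$. Every preconditioner, including those computed inside \trs{}, thus descends from $I$ through at most $\log_2K+2\le\ell$ calls to \upd{}. Since $40\ell^2\delta=0.4$, the hypotheses on $\vartheta$ in Lemmas~\ref{lem:trs} and~\ref{lem:update} hold as long as all earlier calls succeed. By induction, $x_t$, $y_t$ and $w_t$ then have norm at most $1+7rt\le2K$, so the hypotheses on distances hold as well.

By a union bound, all calls succeed with probability at least $9/10$. By Lemma~\ref{lem:outer}, with probability at least $4/5$ they all succeed and the conclusions of that lemma hold. On this event $f(\bar w)-f^*\le\Delta/19$, the depth is $\tO(K)$, and the number of queries is $\tO(KT)$. By Lemmas~\ref{lem:drift}, \ref{lem:trs} and~\ref{lem:update}, the work is
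\[
\tO(dT)\Big(\sqrt T+K+\frac1{\lambda\rho^2}\sum_{t=1}^K\big[D(x_{t^-},x_t)+\theta_tD(x_{t-1},w_t)\big]\Big)=\tO(dTK).
\]
The term $\sqrt T\le K$ accounts for the initial preconditioners, and we used $1/\mu_t=\theta_t/\lambda$ and $r\le\rho$. If a run exceeds any of these three bounds, we stop it and let it return $x_0$. The bounds then hold for every run.

\paragraph{Amplification.} Perform $O(\log(2/\eps))$ independent runs in parallel and project their outputs onto $\cB$. Except with probability $(\eps/8)^2$, one of the resulting candidates has error at most $\Delta/19$.

For a candidate $x$ and $s$ uniform on $[0,1]$, the variable $\inner{g(sx)}x$ has mean $f(x)-f(0)$ and second moment at most $1$. By the median trick, $\tO(\Delta^{-2})$ parallel queries estimate all these means to within $\Delta/8$, except with probability $(\eps/8)^2$. The candidate with the smallest estimate then has error at most $\Delta/19+\Delta/4\le\Delta/2$.

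\paragraph{Conclusion of the proof.} The origin has error at most $1$. Apply the amplified procedure with $\Delta=1,\frac12,\frac14,\dots$ until the error bound is at most $\eps/4$. There are at most $\log_2(8/\eps)\le8/\eps$ phases, so the total failure probability is at most $2(\eps/8)^2\cdot8/\eps=\eps/4$. By \eqref{eq:params}, each phase has depth $\tO(d^{1/3}\eps^{-2/3})$, makes $\tO(d^{1/3}\eps^{-2/3}+\eps^{-2})=\tO(\eps^{-2})$ queries, and performs $\tO(d\eps^{-2})$ work.\qed

\end{document}
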